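\documentclass[letterpaper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ess}{\sigma_{\rm ess}}
\newcommand{\hyp}{g_{\rm hyp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[High frequency spectral gap on Anosov surfaces]{High frequency spectral gap on Anosov surfaces: a uniform bound and a counterexample to the pressure conjecture}
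\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every closed Anosov surface, we find an explicit half-plane which contains no Pollicott--Ruelle resonance of large imaginary part, simultaneously for all finite coverings. It contains Tsujii's half-plane, and it yields two conjectures of Moy in a stronger form. We then construct negatively curved surfaces for which this half-plane is nearly optimal. They disprove the conjecture that the essential spectral gap is always $\frac12\Pr(-2\psi^u)$, even when the curvature is arbitrarily close to a constant.

The gap comes from a Hausdorff--Young inequality at the Ehrenfest time. The examples contain an exactly affine horseshoe with arithmetic lengths, inserted in a Schottky surface by a Newton scheme.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Throughout, $(M,g)$ is a closed connected $C^\infty$ surface. Its geodesic flow $\varphi_t$ acts on $\mathcal M=SM$, has generator $X$ and preserves the Liouville measure $\mu_{\rm L}$. We assume that the flow is Anosov, which is automatic in negative curvature.

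For $\Re z>0$, the Laplace transform of the correlation function $\int (u\circ\varphi_{-t})f\,\dd\mu_{\rm L}$ is $\langle (X+z)^{-1}u,f\rangle$. The resolvent $(X+z)^{-1}$ continues meromorphically to $\C$ \cite{BL07,FS11}, and its poles are the \emph{Pollicott--Ruelle resonances}. The same holds for the covariant derivative $\mathbf X_{\mathcal E}$ along the flow on a unitary flat bundle $\mathcal E\to\mathcal M$. This includes the case of finite coverings of $M$.

Each resonance contributes an explicit term to the large time behavior of correlations. How far one can go with finitely many terms is governed by the \emph{essential spectral gap}
\[\ess:=\inf\{\sigma\in\R~:~\text{there are finitely many resonances with }\Re z>\sigma\}.\]
Let $\psi^u$ be the unstable Jacobian, $\gamma_0>0$ its smallest average against an invariant probability measure, and $\Pr$ the topological pressure. Following the work of Dolgopyat \cite{Dol98} and Liverani \cite{Liv04}, the best general bound is this one \cite{Tsu10,NZ15}.

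\begin{thm}[Tsujii, Nonnenmacher--Zworski] One has $\ess\le-\gamma_0/2$.\end{thm}

Square root cancellation among periodic orbits suggests the smaller value
\[\delta_0:=\tfrac12\Pr(-2\psi^u).\]
This prediction goes back to Dolgopyat--Pollicott \cite{DP98} and to Faure--Weich \cite{FW17}, who formulate it for generic systems. For geodesic flows it is stated in \cite[\S5.7]{Moy26} as follows.

\begin{conj}[Pressure conjecture]\label{conj} Every closed Anosov manifold satisfies $\ess=\delta_0$.\end{conj}

\subsubsection{Random coverings}
Building on the strong convergence theorem of Magee--Puder--van Handel \cite{MPvH}, Moy \cite[Theorem 1.7]{Moy26} proved the following. Fix a compact subset of $\{\Re z>\delta_0\}$. Then, asymptotically almost surely (a.a.s.), a uniformly random covering $M_n\to M$ of degree $n$ has no new resonance in that set.

He left the high frequencies open. He conjectured that the gap $\gamma_0/2$ holds beyond a frequency which is the same for all unitary flat bundles \cite[Conjecture 1.14]{Moy26}. He also conjectured that a.a.s.\ $M_n$ has no new resonance in the whole half-plane $\{\Re z>-\gamma_0/2+\varepsilon\}$ \cite[Conjecture 1.13]{Moy26}.

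\subsection{Main results}
Our results involve a third constant,
\begin{equation}\label{eq:beta}
\beta_0:=\inf_{q\ge1}\frac{\Pr(-q\psi^u)}{2q-1}.
\end{equation}
We show in Appendix \ref{app:beta} that
\begin{equation}\label{eq:order}
-\gamma_0\le\delta_0\le\beta_0\le-\frac{\gamma_0}2 .
\end{equation}
The last inequality is strict unless some invariant measure with Lyapunov exponent $\gamma_0$ has entropy at least $\gamma_0/2$.

\begin{thm}\label{thm:gap}
Let $M$ be a closed Anosov surface and let $\varepsilon>0$. There are $C,N>0$ such that, for every unitary flat bundle $\mathcal E\to\mathcal M$ of finite rank, $\mathbf X_{\mathcal E}$ has no resonance in
\[\{z\in\C~:~\Re z\ge\beta_0+\varepsilon,\ |\Im z|\ge C\}.\]
In this region, for all smooth sections $u$ of $\mathcal E$ and $f$ of $\mathcal E^*$,
\[|\langle(\mathbf X_{\mathcal E}+z)^{-1}u,f\rangle|\le C|\Im z|^N\|u\|_{C^1}\|f\|_{C^1}.\]
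In particular $\ess\le\beta_0$.
\end{thm}

Our main result is that $\beta_0$ cannot be replaced by $\delta_0$, already for the trivial bundle. Write $K$ for the Gauss curvature. For a closed orbit $\gamma$, let $\ell(\gamma)$ be its length and $\ell^\sharp(\gamma)$ its primitive length, and put $\Pi(t):=\sum_{\ell(\gamma)\le t}\ell^\sharp(\gamma)$. An \emph{exponential polynomial} is a finite sum of terms $ct^j\ee^{zt}$ with $c,z\in\C$.

\begin{thm}\label{thm:ex}
Let $0<d<\frac12$, $\kappa>0$ and $\varepsilon>0$. There is a closed oriented surface with a $C^\infty$ metric of negative curvature such that:
\begin{enumerate}
\item $\min(1,\kappa)-\varepsilon\le\sqrt{-K}\le\max(1,\kappa)+\varepsilon$, and $\gamma_0\le1+\varepsilon$;
\item $\Pr(-q\psi^u)\le\max\big(d-q,\ \kappa(1-q)\big)+\varepsilon$ for all $q\in[0,2]$;
\item $\ess\ge d-1-\varepsilon$;
\item $\Pi(t)$ is not the sum of an exponential polynomial and of a term $\mathcal O(\ee^{(d-\varepsilon)t})$.
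\end{enumerate}
\end{thm}

\begin{cor}\label{cor:ex}
Conjecture \ref{conj} is false. More precisely, for every $\varepsilon>0$, each of the following properties holds for some closed negatively curved surface.
\begin{enumerate}
\item[(a)] $-1-\varepsilon\le K\le-1$ and $\ess>\delta_0$.
\item[(b)] $\ess\ge-(\frac12+\varepsilon)\gamma_0$, whereas $\delta_0\le-(\frac34-\varepsilon)\gamma_0$.
\item[(c)] $-b-\varepsilon\le\ess/\gamma_0\le\beta_0/\gamma_0\le-b+\varepsilon$, where $b\in[\frac12,1]$ is prescribed.
\item[(d)] $-1-\varepsilon\le K\le-\frac14+\varepsilon$, and $\Pi(t)$ is not the sum of an exponential polynomial and of a term $\mathcal O(\ee^{(1-\varepsilon)h_{\rm top}t})$.
\end{enumerate}
\end{cor}

By (b), Tsujii's bound can be nearly attained while the conjectured value lies far to its left. By (c), Theorem \ref{thm:gap} is nearly attained throughout the range of $\beta_0/\gamma_0$ allowed by \eqref{eq:order}. By (d), the power saving in the prime geodesic theorem of Pollicott--Sharp \cite{PS98} can be arbitrarily small, and no finite number of correction terms repairs this.

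\subsection{Spectral gap for random coverings}
Theorem \ref{thm:gap} contains \cite[Conjecture 1.14]{Moy26}. The next statement contains \cite[Conjecture 1.13]{Moy26}, and gives the uniform mixing anticipated in \cite[Remark 1.16]{Moy26} with an explicit rate. A function on $SM_n$ is \emph{new} if its sums over the fibers of $SM_n\to SM$ vanish.

\begin{cor}\label{cor:cov}
Let $M$ be a closed Anosov surface and let $\varepsilon>0$. A.a.s., a uniformly random covering $M_n\to M$ has no new resonance in $\{\Re z\ge\beta_0+\varepsilon\}$. Moreover, there are $C,k$ independent of $n$ such that a.a.s., for all new smooth functions $u,f$ and all $t\ge0$,
\[\Big|\int_{SM_n}(u\circ\varphi_{-t})f\,\dd{\rm vol}\Big|\le C\ee^{(\beta_0+\varepsilon)t}\|u\|_{H^k(SM_n)}\|f\|_{H^k(SM_n)}.\]
\end{cor}

\subsection{The case of hyperbolic surfaces}
If $K\equiv-1$, then $\Pr(-q\psi^u)=1-q$, and $\delta_0$, $\beta_0$ and $-\gamma_0/2$ all equal $-\frac12$. So does $\ess$, because the resonances are then determined by the Laplace spectrum \cite{DFG15}. Corollary \ref{cor:ex}(a) shows that the identity $\ess=\delta_0$ does not survive under any pinching assumption.

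\subsection{Related works}
\subsubsection{Upper bounds}
For open partially expanding maps, Faure and Weich \cite{FW17} obtained a bound which in some cases improves both the pressure bound and the analogue of Tsujii's bound. When the expansion is constant, it corresponds to $q=3/2$ in \eqref{eq:beta}. Pressure conditions for damped waves appear in \cite{Sch10}. The idea of interpolating between an $L^2$ bound and a dispersive bound at the Ehrenfest time underlies the entropy estimate of Anantharaman--Nonnenmacher \cite{AN07}.

High frequency estimates that are uniform over families of coverings were obtained by Magee--Naud \cite{MN20} for Schottky surfaces, with a nonexplicit gap. For Abelian coverings of Anosov flows, see \cite{CLM26}.

\subsubsection{Lower bounds}
Jin and Zworski \cite{JZ17} proved $\ess>-\infty$ by means of a local trace formula, and Naud's appendix to their paper gives explicit lower bounds in terms of the pressure. These bounds lie to the left of $\delta_0$. Under a pinching condition, Faure and Tsujii \cite{FT24} describe a first band of resonances, without locating its right edge.

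The arithmetic mechanism used below is known in toy models. Dyatlov and Jin \cite{DJ17} exhibit Cantor sets, attached to open quantum baker's maps, whose uncertainty exponent is very close to the trivial one. Our task is to make such a structure appear exactly in a Riemannian geodesic flow, and to detect it in the spectrum of a closed surface.

\subsection{Overview of the proof}
\subsubsection*{Step 1. The uniform gap}
At frequency $1/h$, we cut unstable curves into arcs of length $h$ and flow each arc until it has unit size. The resulting transfer operator is the product of a diagonal weight and of an operator resembling a discrete Fourier transform. The Hausdorff--Young inequality leads to \eqref{eq:beta}. The bundle only enters through constant unitary matrices (\S\ref{sec:gap}).

\subsubsection*{Step 2. Prescribing geodesics on a Cantor set}
We show that a small analytic contact transformation can be realized exactly, on a sufficiently sparse Cantor set of geodesics, by a smooth conformal change of the hyperbolic metric (\S\ref{sec:real}).

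\subsubsection*{Step 3. An arithmetic horseshoe}
We apply this to a Schottky surface. The result is an affine horseshoe with $m\approx D^d$ branches and integer expansion $D$, whose lengths are given by a quadratic form in the symbols. Since $m^2\ll D$, the phases $\ee^{\ii\lambda\ell(\gamma)}$ are almost aligned along a sequence $\lambda\to\infty$ (\S\ref{sec:horse}).

\subsubsection*{Step 4. Closing the surface and finding resonances}
We embed the horseshoe in a closed surface whose pressure we control. Averaging the trace formula over two parameters removes every orbit outside the horseshoe, and Baire's theorem concludes (\S\ref{sec:main}).

\subsection*{Notations}
We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ when also $g\lesssim f$. The linearized Poincar\'e map of a closed orbit $\gamma$ is $P_\gamma$, and $\Lambda(\gamma)=\int_\gamma\psi^u$. Sums over closed orbits include iterates. On $\C^2$ we use the maximum norm, and $B(\zeta,r)$ is a complex ball.

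\section{Geometric preliminaries}

\subsection{Unstable Jacobian and pressure}
Let $J_t(p)=\exp\int_0^t\psi^u(\varphi_sp)\,\dd s$ be the expansion along $E_u(p)$. Then $J_t\gtrsim_\varepsilon\ee^{(\gamma_0-\varepsilon)t}$. Since the flow preserves volume, the contraction along $E_s(p)$ is $\asymp J_t(p)^{-1}$.

We use two standard descriptions of the pressure \cite{PP90}. First, if $s>\Pr(-q\psi^u)$ and $\varepsilon_0>0$, then every $(\varepsilon_0,n)$-separated set $S$ satisfies
\begin{equation}\label{eq:sep}
\sum_{p\in S}J_n(p)^{-q}\lesssim_{s,\varepsilon_0}\ee^{sn}.
\end{equation}
Second, $\Pr(-q\psi^u)$ is the abscissa of convergence of $\sum_\gamma\ee^{-q\Lambda(\gamma)-s\ell(\gamma)}$.

\subsection{Adapted charts}
Let $\alpha$ be the contact form. By Hurder--Katok \cite{HK90}, the weak stable and weak unstable distributions are $C^{1+\nu}$ for every $\nu<1$. The strong distributions are their intersections with $\ker\alpha$, so they have the same regularity.

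Near a short strong unstable curve $W$ we define $C^{1+\nu}$ coordinates $(x,y,s)$ as follows. The function $x$ is constant on weak stable leaves. The function $y$ is constant on weak unstable leaves and vanishes on $W$. The function $s$ satisfies $Xs=1$ and vanishes on the strong stable leaves through $W$.

Then $X=\partial_s$, the strong stable leaves are the $y$-lines, and $\alpha=\dd s+b(x,y)\dd x$ with $b(x,0)=0$. Write $\dd\alpha=\omega(x,y)\,\dd y\wedge\dd x$. The function $\omega$ is $C^\nu$ and does not vanish, and $b(x,y)=\int_0^y\omega(x,y')\dd y'$ by Stokes' formula. Strong unstable leaves are tangent to $\ker\alpha$, so they are the curves
\begin{equation}\label{eq:leaves}
y=\text{const},\qquad \frac{\dd s}{\dd x}=-\int_0^y\omega(x,y')\,\dd y'.
\end{equation}

Fix finitely many such charts, defined on $\{|x|,|y|,|s|<10\delta\}$ with $\delta$ small, such that the boxes $\mathcal B_i=\{|x|,|y|,|s|<\delta\}$ cover $\mathcal M$. Let $W_i$ be the $x$-axis of the $i$-th chart. Flat bundles are trivialized on each chart by a parallel unitary frame.

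\subsection{Transport along weak stable leaves}
For a smooth section $f$ of $\mathcal E^*$ and $\Re z>0$, set
\[F_z(p):=\int_0^{\infty}\ee^{-zt}f(\varphi_tp)\,\dd t,\]
where $f(\varphi_tp)$ is carried back to $p$ by parallel transport. Then
\[\langle(\mathbf X_{\mathcal E}+z)^{-1}u,f\rangle=\int_{\mathcal M}\langle u,F_z\rangle\,\dd\mu_{\rm L}.\]

\begin{lem}\label{lem:sinai}
Let $t\in\R$ and let $p'$ lie on the local strong stable leaf of $\varphi_tp$. Identify the fibers at $p$ and $p'$ by transport along the orbit and then along this leaf. Then $F_z(p)-\ee^{-zt}F_z(p')$ extends holomorphically to $\Re z>-\gamma_0$. For $-\gamma_0+\varepsilon\le\Re z\le2$, it is bounded by $C_\varepsilon\ee^{C|t|}\|f\|_{C^1}$, uniformly in $\mathcal E$.
\end{lem}
\begin{proof}
The difference equals
\[\int_0^t\ee^{-zs}f(\varphi_sp)\,\dd s+\ee^{-zt}\int_0^\infty\ee^{-zs}\big(f(\varphi_{s+t}p)-f(\varphi_sp')\big)\dd s.\]
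By flatness, the last two values of $f$ may be compared along the stable arc which joins $\varphi_{s+t}p$ to $\varphi_sp'$. Its length is $\mathcal O(\ee^{-(\gamma_0-\varepsilon/2)s})$.
\end{proof}

\section{High frequency estimates}\label{sec:gap}

In this section all constants are independent of $\mathcal E$ and $h$. Fix $\sigma_0>\beta_0$, so that $\sigma_0>-\gamma_0$. Choose $q\in(1,\infty)$ with
\begin{equation}\label{eq:q}
\Pr(-q\psi^u)<(2q-1)\sigma_0.
\end{equation}
The exponent $\nu\in(\frac12,1)$ will be taken close to $1$. For small $h>0$ we consider $z=\sigma+\ii\lambda$ in
\[\mathcal D_h:=\{\sigma_0\le\sigma\le2,\ h^{-1}\le|\lambda|\le2h^{-1}\}.\]

\subsection{The transfer operator at the Ehrenfest time}
For $k=(i,j)$ with $j\in\mathbb Z$ and $|jh|\le\delta+h$, let $I_k=[(j-1)h,(j+1)h]$, viewed as an arc of $W_i$ with center $p_k$. Let $\chi_k(x)=\chi(x/h-j)$, where $\chi\in C_c^\infty(-1,1)$ and $\sum_j\chi(\cdot-j)=1$.

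Let $t_k$ be the first time at which $J_{t_k}(p_k)=c_0/h$. Thus $t_k\asymp|\log h|$. If the constant $c_0$ is small enough, $\varphi_{t_k}(I_k)$ lies in one of the boxes, say $\mathcal B_{i(k)}$. In that chart,
\[\varphi_{t_k}(\phi_k(x),0,0)=(x,y_k,s_k(x)),\]
where $\phi_k$ maps a subinterval of $(-\delta,\delta)$ onto $I_k$. Bounded distortion gives $|\phi_k'|\asymp h$ and $\|\phi_k'\|_{C^\nu}\lesssim h$. We extend $s_k$ to $|x|\le2\delta$ using \eqref{eq:leaves}.

Let $\mathcal H$ be the space of families $v=(v_i)$ of $C^\nu$ sections of $\mathcal E$ over the curves $W_i$, supported in $[-\delta,\delta]$. For $k=(i,j)$ and $r\in[1,\infty]$, put
\[\|v\|_k:=\|v_i(h(j+\cdot))\|_{C^\nu([-1,1])},\qquad\|v\|_{(r)}:=\big\|(\|v\|_k)_k\big\|_{\ell^r}.\]
For $\Re z>0$ define $\mathcal I_z(v):=\sum_i\int\langle v_i(x),F_z(x,0,0)\rangle\dd x$.

We write $v=\sum\chi_kv$, change variables by $\phi_k$, and apply Lemma \ref{lem:sinai} with $t=t_k-s_k(x)$. This gives
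\begin{equation}\label{eq:renewal}
\mathcal I_z(v)=\mathcal I_z(\mathcal L_zv)+\mathcal R_z(v),
\end{equation}
where
\[(\mathcal L_zv)_i(x):=\sum_{k:\,i(k)=i}\ee^{-z(t_k-s_k(x))}|\phi_k'(x)|\,U_k(\chi_kv)(\phi_k(x)).\]
Each $U_k$ is a unitary matrix, which does not depend on $x$ because $\mathcal E$ is flat. The functional $\mathcal R_z$ is holomorphic for $\Re z>-\gamma_0$, and $|\mathcal R_z(v)|\le h^{-C}\|f\|_{C^1}\|v\|_{(r)}$ on $\mathcal D_h$.

\subsection{Two counting lemmas}
\begin{lem}\label{lem:count}
For each $i$, an interval of length $h$ contains $y_k$ for at most $\mathcal O(1)$ indices $k$ with $i(k)=i$.
\end{lem}
\begin{proof}
Let $R_k$ be the box $\{|x-jh|\le h/4,\ |y|,|s|\le\delta/2\}$ around $p_k$, and let $R_k'=\varphi_{t_k}(R_k)$. The set $R_k'$ has volume $\asymp h$. Stable arcs in $R_k$ are contracted by a factor $\asymp h$, so $R_k'$ lies in the region $\{|y-y_k|\le Ch\}$ of the chart $i(k)$. It is therefore enough to show that the sets $R_k'$ have bounded overlap.

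If $p\in R_k'$, then $J_{t_k}(\varphi_{-t_k}p)\asymp h^{-1}$. This confines $t_k$ to an interval of bounded length which depends only on $p$. So all the corresponding boxes $R_k$ meet one orbit segment of bounded length. Such a segment meets $\mathcal O(1)$ of these boxes, since $x$ is constant on each passage through a chart.
\end{proof}

\begin{lem}\label{lem:press}
There is $c>0$, independent of $\nu$, such that $\sum_kh^q\ee^{-(2q-1)\sigma_0t_k}\lesssim h^c$.
\end{lem}
\begin{proof}
If $t_k\in[n,n+1)$ then $h\asymp J_n(p_k)^{-1}$. By bounded distortion, these points $p_k$ split into $\mathcal O(1)$ sets which are $(\varepsilon_0,n)$-separated: group them according to $i$ and to the class of $j$ modulo a large constant. By \eqref{eq:sep} and \eqref{eq:q}, their contribution is $\mathcal O(\ee^{-c'n})$ for some $c'>0$. Only integers $n\gtrsim|\log h|$ occur.
\end{proof}

\subsection{A Hausdorff--Young inequality}
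Let $a=(a_k)$ be a family of vector valued $C^\nu$ functions supported in $[-\delta,\delta]$. Write $\|a\|_r$ for the $\ell^r$ norm of $(\|a_k\|_{C^\nu})_k$, and define $\mathcal Fa\in\mathcal H$ by
\[(\mathcal Fa)_i=\sum_{k:\,i(k)=i}\ee^{\ii\lambda s_k}a_k.\]

\begin{prop}\label{prop:HY}
Let $\vartheta\in[0,1]$, $\frac1r=\frac{1-\vartheta}2$ and $\frac1{r'}=\frac{1+\vartheta}2$. Then
\[\|\mathcal Fa\|_{(r)}\lesssim h^{-\frac{1-\vartheta}2-\frac{1-\nu}2}\|a\|_{r'}.\]
\end{prop}
\begin{proof}
Since $|\lambda|h\le2$, we have $\|\mathcal Fa\|_{(\infty)}\lesssim\|a\|_1$. By the Riesz--Thorin theorem for Banach valued sequences \cite[Theorem 5.1.2]{BeL76}, it remains to treat $\vartheta=0$.

\textbf{1.} Let $i(k)=i(l)$ and $y_k\ne y_l$. By \eqref{eq:leaves}, $s_k-s_l=(y_l-y_k)\Theta$, where $|\Theta'|\asymp1$ and $\|\Theta'\|_{C^\nu}\lesssim1$. We take $\Theta$ as a new variable. The Fourier transform of a compactly supported $C^\nu$ function decays like $|\cdot|^{-\nu}$, hence
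\[\Big|\int\ee^{\ii\lambda(s_k-s_l)}\langle a_k,a_l\rangle\,\dd x\Big|\lesssim\Big(1+\frac{|y_k-y_l|}h\Big)^{-\nu}\|a_k\|_{C^\nu}\|a_l\|_{C^\nu}.\]
This bound is trivial when $y_k=y_l$. Lemma \ref{lem:count} and Schur's test now give
\begin{equation}\label{eq:L2}
\|\mathcal Fa\|_{L^2}\lesssim h^{-\frac{1-\nu}2}\|a\|_2 .
\end{equation}

\textbf{2.} Fix an arc $I_l$ and a point $x_0\in I_l$. As functions of $x\in I_l$,
\[\ee^{\ii\lambda s_k(x)}a_k(x)=\ee^{\ii\lambda s_k(x_0)}\ee^{\ii\lambda s_k'(x_0)(x-x_0)}a_k(x_0)+\mathcal O(h^\nu\|a_k\|_{C^\nu}),\]
with the error measured in the rescaled norm $\|\cdot\|_l$. We expand the second exponential in a power series. With $a^{(n)}_k=(s_k')^na_k$, we get
\[\|\mathcal Fa\|_l\lesssim\sum_{n\ge0}\frac{C^n}{n!}|\mathcal Fa^{(n)}(x_0)|+h^\nu\|a\|_1 .\]
Take the quadratic mean over $x_0\in I_l$, and then the $\ell^2$ norm over the $\mathcal O(h^{-1})$ indices $l$. We have $\|a^{(n)}\|_2\le C^{n+1}\|a\|_2$ and $\|a\|_1\lesssim h^{-1/2}\|a\|_2$. So \eqref{eq:L2} gives
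\[\|\mathcal Fa\|_{(2)}\lesssim h^{-\frac12}\big(h^{-\frac{1-\nu}2}+h^{\nu-\frac12}\big)\|a\|_2,\]
and the first term dominates.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
\textbf{1.} Take $\vartheta=1/(2q-1)$ in Proposition \ref{prop:HY}. We have $\mathcal L_zv=\mathcal Fa$ with $\|a_k\|_{C^\nu}\lesssim h\ee^{-\sigma_0t_k}\|v\|_k$. Since $\frac1{r'}=\frac1r+\vartheta$, H\"older's inequality gives
\[\|a\|_{r'}\lesssim\Big(\sum_k(h\ee^{-\sigma_0t_k})^{1/\vartheta}\Big)^{\vartheta}\|v\|_{(r)}.\]
Now $\frac1\vartheta-\frac{1-\vartheta}{2\vartheta}=q$. By Lemma \ref{lem:press},
\[\|\mathcal L_z\|_{(r)\to(r)}\lesssim h^{-\frac{1-\nu}2}\Big(\sum_kh^q\ee^{-(2q-1)\sigma_0t_k}\Big)^\vartheta\lesssim h^{c\vartheta-\frac{1-\nu}2}.\]
Choose $\nu$ with $1-\nu<c\vartheta$. For small $h$ we get $\|\mathcal L_z\|\le\frac12$ on $\mathcal D_h$.

By \eqref{eq:renewal}, $\mathcal I_z=\mathcal R_z\circ(\operatorname{Id}-\mathcal L_z)^{-1}$ when $z\in\mathcal D_h$ and $\Re z>0$. The right-hand side continues $\mathcal I_z$ holomorphically to the interior of $\mathcal D_h$, with norm at most $2h^{-C}\|f\|_{C^1}$.

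\textbf{2.} Decompose $u=\sum u_i$ with $u_i$ supported in $\mathcal B_i$. In the $i$-th chart, $\dd\mu_{\rm L}$ is a constant multiple of $|\omega|\dd x\dd y\dd s$. By Lemma \ref{lem:sinai}, $F_z(x,y,s)-\ee^{zs}F_z(x,0,0)$ is holomorphic and $\mathcal O(\|f\|_{C^1})$ on $\mathcal D_h$. Up to a holomorphic term of size $\mathcal O(\|u\|_{C^0}\|f\|_{C^1})$, the function $\langle(\mathbf X_{\mathcal E}+z)^{-1}u,f\rangle$ is therefore a constant multiple of $\mathcal I_z(v_z)$, where
\[v_{z,i}(x)=\int\ee^{zs}u_i(x,y,s)|\omega(x,y)|\,\dd y\dd s,\qquad\|v_z\|_{(r)}\lesssim h^{-1}\|u\|_{C^1}.\]
So every matrix coefficient of the resolvent is holomorphic and polynomially bounded in the interior of $\mathcal D_h$. We take $\sigma_0=\beta_0+\varepsilon/2$ and let $h$ vary. The estimate is trivial for $\Re z\ge1$, and the theorem follows.\qed

\subsection{Proof of Corollary \ref{cor:cov}}
New functions are the sections of a unitary flat bundle $\mathcal E_n$, and new resonances are those of $\mathbf X=\mathbf X_{\mathcal E_n}$. Let $C,N$ be given by Theorem \ref{thm:gap}, with $N$ an integer. By \eqref{eq:order}, the compact set $\mathcal K=\{\beta_0+\varepsilon\le\Re z\le1,\ |\Im z|\le C\}$ lies in $\{\Re z>\delta_0\}$.

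By \cite[Theorems 1.10 and 5.6]{Moy26}, a.a.s.\ the resolvent is holomorphic on $\mathcal K$ and bounded there by a constant independent of $n$, as an operator on an anisotropic Sobolev space. Together with Theorem \ref{thm:gap}, this proves the first claim.

The anisotropic space is defined by scalar operators acting in unitary trivializations \cite[Appendix B]{Moy26}. Hence it lies between $H^k$ and $H^{-k}$ for some $k$, with constants independent of the bundle. The embedding $H^3\subset C^1$ is uniform as well. Thus $\langle(\mathbf X+z)^{-1}u,f\rangle$ is $\mathcal O((1+|z|)^N\|u\|_{H^k}\|f\|_{H^k})$ on the strip $\beta_0+\varepsilon\le\Re z\le1$. It remains to move the contour to $\Re z=\beta_0+\varepsilon$ in
\[\langle\ee^{-t\mathbf X}u,f\rangle=\frac1{2\pi\ii}\int_{\Re z=1}\frac{\ee^{zt}}{(2-z)^{N+2}}\big\langle(\mathbf X+z)^{-1}(\mathbf X+2)^{N+2}u,f\big\rangle\,\dd z,\]
and to increase $k$ by $N+2$.\qed

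\section{Prescribing geodesics on a Cantor set}\label{sec:real}

\subsection{Coordinates on $S\HH$}
Let $(\HH,\hyp)$ be the upper half-plane. We identify $S\HH$ with $\mathrm{PSL}_2(\R)$ so that the identity is the upward vector at $\ii$. Put
\[n^+(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad n^-(p)=\begin{pmatrix}1&0\\p&1\end{pmatrix},\quad a(s)=\begin{pmatrix}\ee^{s/2}&0\\0&\ee^{-s/2}\end{pmatrix}.\]
We call $(\zeta,s)$, with $\zeta=(x,p)$, the \emph{label} of $n^+(x)n^-(p)a(s)$. The pair $\zeta$ describes the geodesic from $x$ to $x+1/p$. The geodesic flow is the translation in $s$, and the contact form is
\[\alpha=\dd s+2p\,\dd x.\]

On $\HH$ we use the coordinates $t=|w|^2$ and $\xi=\Re w$. For small $\zeta$, the geodesic $\zeta$ is the straight line
\[\xi=\xi_\zeta(t):=A+Bt,\qquad A=\frac{x(1+xp)}{1+2xp},\quad B=\frac p{1+2xp},\]
run with $t$ increasing. Note that $(A,B)=\zeta+\mathcal O(|\zeta|^3)$. The length element of a graph $\xi(t)$ is $\mathsf L\,\dd t$, where
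\[\mathsf L=\frac{(1-4\xi\dot\xi+4t\dot\xi^2)^{1/2}}{2(t-\xi^2)}.\]
The integral of a function $f(t,\xi)$ along the geodesic $\zeta$ is thus
\begin{equation}\label{eq:xray}
If(\zeta)=\sqrt{1-4AB}\int\frac{f(t,A+Bt)}{2(t-(A+Bt)^2)}\,\dd t.
\end{equation}

\subsection{Scattering maps}
Let $f(t,\xi)$ be smooth, real, and zero for $t\notin[\frac14,2]$. Start from a unit vector with small $\zeta$, based at a point where $t<\frac14$. Follow the geodesic of $(1+f)^2\hyp$ until $t>2$, and then go back for the same time with the hyperbolic flow. The resulting map on labels is the \emph{scattering map} $\mathcal S_f$.

It commutes with translations in $s$ and preserves $\alpha$. If $f'$ is supported at later values of $t$ than $f$, then $\mathcal S_{f+f'}=\mathcal S_{f'}\mathcal S_f$.

\begin{defi}
A \emph{contact map} on an open set $U\subset\C^2$ is a holomorphic map
\[F(\zeta,s)=(\zeta+v(\zeta),s+c(\zeta))\]
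which is real on real points and preserves $\alpha$. Its \emph{size} is $|F|_U=\sup_U(|v|+|c|)$. With $v=(v_1,v_2)$, we set $\phi_F:=c+2pv_1$.
\end{defi}

The condition $F^*\alpha=\alpha$ reads
\begin{equation}\label{eq:cartan}
\dd\phi_F=2v_1\,\dd p-2v_2\,\dd x-2v_2\,\dd v_1 .
\end{equation}
For real $\zeta_0$, let $\mathcal T(\zeta_0,r)$ be the tube $\{(t,\xi)\in[\frac14,2]\times\C:|\xi-\xi_{\zeta_0}(t)|<r\}$. A function on a tube is \emph{admissible} if it is smooth, holomorphic in $\xi$, real on real points, and zero near $t=\frac14$ and $t=2$.

In the next two lemmas, $C_0$ is a large absolute constant, $\zeta_0$ is real, and $|\zeta_0|$ and all radii are at most $1/C_0$.

\begin{lem}[One correction]\label{lem:one}
Let $e\le r/C_0$. Let $F$ be a contact map of size at most $e$ on $B(\zeta_0,4r)$. Let $f$ be admissible on $\mathcal T(\zeta_0,20r)$, with $|f|+|\nabla f|\le e$. Then $\mathcal S_fF$ extends to a contact map on $B(\zeta_0,r)$, and
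\[|\mathcal S_fF|_{B(\zeta_0,r)}\lesssim r^{-1}\sup_{B(\zeta_0,2r)}|\phi_F-If|+r^{-2}e^2 .\]
\end{lem}
\begin{proof}
\textbf{1.} Let $z\in\C$. The Euler--Lagrange equation of $(1+zf)\mathsf L$ has the form $\ddot\xi=\mathcal O(|z|e)$, with a right-hand side which is holomorphic in $(\xi,\dot\xi,z)$. The lines $\zeta\in B(\zeta_0,4r)$ lie in $\mathcal T(\zeta_0,16r)$. For $|z|\le c_1r/e$, with $c_1$ a small absolute constant, the solutions issued from these lines stay in $\mathcal T(\zeta_0,20r)$.

The exit line and the length of the solution are holomorphic in $(\zeta,z)$. Hence $\mathcal S_{zf}$ extends holomorphically to $B(\zeta_0,4r)$, with size $\mathcal O(|z|e)$. The map $\mathcal S_f$ preserves $\alpha$ by analytic continuation.

\textbf{2.} For real $\zeta$, the derivative of $\phi_{\mathcal S_{zf}}$ at $z=0$ is the value of $\alpha$ on the variation of the exit vector, taken at a fixed time. By the first variation formula, this is the variation of the hyperbolic length of the perturbed geodesic. Its length for $(1+zf)^2\hyp$ is fixed, so the derivative equals $-If$. Cauchy's estimate in $z$ then gives
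\[\phi_{\mathcal S_f}=-If+\mathcal O(e^2/r)\quad\text{on }B(\zeta_0,4r).\]

\textbf{3.} On $B(\zeta_0,2r)$, the map $F'=\mathcal S_fF$ has size $\mathcal O(e)$. Cauchy's estimate in $\zeta$ gives $\phi_{F'}=\phi_{\mathcal S_f}+\phi_F+\mathcal O(e^2/r)$ there. Finally, by \eqref{eq:cartan} and $c=\phi-2pv_1$,
\[|F'|_{B(\zeta_0,r)}\lesssim r^{-1}\Big(\sup_{B(\zeta_0,2r)}|\phi_{F'}|+|F'|^2_{B(\zeta_0,2r)}\Big).\qedhere\]
\end{proof}

\begin{lem}[Inverting the X-ray transform]\label{lem:xray}
Let $J\subset[1,2]$ be an interval of length $\eta$, and let $r\le R\eta/C_0$. Let $\phi$ be holomorphic on $B(\zeta_0,R)$, real on real points, and bounded by $e$. There is an admissible function $f$ on $\mathcal T(\zeta_0,40r)$, supported in $t\in\operatorname{int}J$ and depending linearly on $\phi$, such that
\[If=\phi\ \text{ on }B(\zeta_0,2r),\qquad\|f\|_{C^l}\le C_l\,e\,r^{-l-1}\quad(l\ge0).\]
\end{lem}
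\begin{proof}
\textbf{1.} Fix $\varpi\in C_c^\infty(0,1)$ with $\varpi\ge0$, and $\varpi\ge1$ on $[\frac13,\frac23]$. Expanding in Legendre polynomials, we see that the coefficients of a polynomial of degree $k$ are at most $C^{k+1}$ times its norm in $L^2([\frac13,\frac23])$. So the Gram matrix of $1,y,\dots,y^k$ in $L^2(\varpi\,\dd y)$ has an inverse of norm at most $C^{k+1}$.

Given $m_0,\dots,m_k$, there is therefore a function $f_k$, equal to $\varpi$ times a polynomial of degree at most $k$, such that
\begin{equation}\label{eq:moments}
\int_0^1f_k(y)y^j\,\dd y=m_j\quad(0\le j\le k),\qquad\|f_k\|_{C^l}\le C_lC^k\max_j|m_j|.
\end{equation}

\textbf{2.} Write $t=t_0+\eta y$ on $J$, and $\xi_\zeta(t)-\xi_{\zeta_0}(t)=A'+B'y$. As a function of $(A',B')$, the quotient $\phi/\sqrt{1-4AB}$ is holomorphic on a ball of radius $R\eta/C$. Its Taylor series $\sum c_{ij}A'^iB'^j$ thus satisfies $|c_{ij}|\le2e(C/R\eta)^{i+j}$. Let $f_k$ solve \eqref{eq:moments} with $m_j=c_{k-j,j}/\binom kj$, and set
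\[f(t,\xi):=\frac{2(t-\xi^2)}\eta\sum_{k\ge0}f_k(y)\big(\xi-\xi_{\zeta_0}(t)\big)^k.\]
If $C_0$ is large, the series and its $y$-derivatives converge geometrically on $\mathcal T(\zeta_0,80r)$. Since $r\le\eta$, the bounds follow. The identity $If=\phi$ follows from \eqref{eq:xray} and the binomial formula.
\end{proof}

\subsection{Realizing jets}
The next statement is in the spirit of Klingenberg--Takens \cite{KT72}.

\begin{prop}\label{prop:jet}
Let $F$ be a contact map near $0$ with $F=\operatorname{Id}+\mathcal O(|\zeta|^3)$, and let $N\ge4$. There is $f=\sum_{k=4}^Nf_k(t)\xi^k$, with $f_k\in C_c^\infty(\frac14,\frac12)$, such that $\mathcal S_f=F+\mathcal O(|\zeta|^N)$ on a complex neighborhood of $0$.
\end{prop}
\begin{proof}
Put $F_4=F^{-1}$, and suppose that $F_k=\operatorname{Id}+\mathcal O(|\zeta|^{k-1})$. By \eqref{eq:cartan}, $\phi_{F_k}=\mathcal O(|\zeta|^k)$. By \eqref{eq:xray},
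\[I(f_k\xi^k)=\int\frac{f_k(t)}{2t}(x+pt)^k\,\dd t+\mathcal O(|\zeta|^{k+2}).\]
Choosing $k+1$ moments of $f_k$, we match the part of degree $k$ of $\phi_{F_k}$. We take $f_k$ supported after the previous functions.

Lemma \ref{lem:one}, with $e\asymp r^{k-1}$, shows that $F_{k+1}:=\mathcal S_{f_k\xi^k}F_k$ has size $\mathcal O(r^k+r^{2k-4})=\mathcal O(r^k)$ on $B(0,r)$. At the end, $\mathcal S_fF^{-1}=F_{N+1}=\operatorname{Id}+\mathcal O(|\zeta|^N)$.
\end{proof}

\subsection{The Newton scheme}
Lemma \ref{lem:xray} shrinks the domain by a large factor, so it cannot be iterated on a fixed open set. Near a Cantor set this loss is harmless, because the set splits into smaller and smaller clusters that can be treated separately.

Let $D$ be large and put $\varrho_k=D^{-k-1/4}$. We say that a compact set $Z\subset\R^2\cap B(0,D^{-1/4})$ is \emph{sparse} if, for each $k\ge1$, there is a finite set $Z^k\subset Z$ such that:
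\begin{itemize}
\item every point of $Z$ is within $\varrho_k/2$ of $Z^k$;
\item $|\xi_\zeta(t)-\xi_{\zeta'}(t)|>100\varrho_k$ for all distinct $\zeta,\zeta'\in Z^k$ and all $t\in[1,2]$.
\end{itemize}

\begin{prop}\label{prop:newton}
Let $D$ be large enough and let $Z$ be sparse. Let $F$ be a contact map of size at most $D^{-400}$ on the complex $D^{-2}$-neighborhood of $Z$. There is a smooth real function $f$ with $\|f\|_{C^2}\le D^{-1}$, supported in $\{1\le t\le2\}$ and within $D^{-10}$ of the lines of $Z$, such that
\[\mathcal S_fF=\operatorname{Id}\quad\text{on }Z\times\R.\]
The map $F\mapsto f$ is continuous from the uniform topology to the $C^\infty$ topology.
\end{prop}
\begin{proof}
\textbf{1.} For $n\ge0$, let
\[r_n=\varrho_{(n+3)^2},\quad Z_n=Z^{(n+3)^2},\quad J_n=[2-2^{-n},2-2^{-n-1}],\quad e_n=r_{n+1}^{20}D^{-2^n}.\]
We construct $f_n$, supported in $t\in J_n$, such that $F_0:=F$ and $F_{n+1}:=\mathcal S_{f_n}F_n$ have the following property: $F_n$ is a contact map of size at most $e_n$ on $\bigcup_{\zeta\in Z_n}B(\zeta,r_n)$. This holds for $n=0$, since $e_0=D^{-326}$.

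Assume that it holds for $n$, and put $r=r_{n+1}=D^{-2n-7}r_n$. For each $\zeta\in Z_{n+1}$, the map $F_n$ is defined on $B(\zeta,r_n/2)$. Lemma \ref{lem:xray}, with $J=J_n$ and $R=r_n/2$, gives a function on $\mathcal T(\zeta,40r)$ whose X-ray transform is $\phi_{F_n}$ on $B(\zeta,2r)$.

On real points we multiply this function by a cutoff at scale $r$, equal to $1$ on $\mathcal T(\zeta,20r)$. The tubes are disjoint over $t\in[1,2]$. Let $f_n$ be the sum of these functions. Then
\begin{equation}\label{eq:fn}
\|f_n\|_{C^l}\le C_le_nr^{-l-1}=C_l\,r_{n+1}^{19-l}D^{-2^n}.
\end{equation}
We apply Lemma \ref{lem:one} with $e=Ce_nr^{-2}$. On each ball $B(\zeta,r)$ it gives
\[|F_{n+1}|\le Ce_n^2r^{-6}=Cr_{n+1}^{34}D^{-2^{n+1}}\le e_{n+1}.\]
The last inequality holds because $34((n+4)^2+\frac14)\ge20((n+5)^2+\frac14)+1$.

\textbf{2.} The exponent of $D^{-1}$ in $r_n$ grows only quadratically. By \eqref{eq:fn}, the series $f=\sum f_n$ converges in every $C^l$, uniformly in $F$, and $\|f\|_{C^2}\le D^{-1}$. Each $f_n$ depends continuously on $F$, hence so does $f$.

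Let $\zeta\in Z$. A geodesic of $(1+f)^2\hyp$ which enters with label $F(\zeta,s)$ crosses the slabs $J_0,J_1,\dots$ in this order. It leaves $J_n$ with label $F_{n+1}(\zeta,s)$, and this tends to $(\zeta,s)$. By continuity at $t=2$, the geodesic exits with label $(\zeta,s)$.
\end{proof}

\section{An arithmetic horseshoe}\label{sec:horse}

Fix $0<d<d'<\frac12$ and $\theta>0$ with $d<d'(1-2\theta)$. In particular $d+\theta<\frac12$. For a large integer $D$, put
\[T=\log D,\quad m=\lfloor D^d\rfloor,\quad Q=D^{d+\theta},\quad\rho=D^{-\theta},\quad a_j=j/Q\quad(1\le j\le m).\]
Thus $0<a_j\le\rho$, and the spacing $1/Q$ is much larger than $D^{-1/2}$.

\subsection{A Schottky group}
Define $G_j=n^+(a_j)\,a(-T)\,n^-(-a_j)$, that is,
\[G_jw=a_j+\frac1{D(w^{-1}-a_j)}.\]
The $2m$ discs $\Delta_j^+=\{|w-a_j|<D^{-1/2}\}$ and $\Delta_j^-=\{|w^{-1}-a_j|<D^{-1/2}\}$ have disjoint closures, and $G_j$ maps the exterior of $\Delta_j^-$ onto $\Delta_j^+$. So the $G_j$ generate a Schottky group $\Gamma_0$. The complement $\mathcal U$ of the discs in $\HH$ is a fundamental domain. Let $Y=\Gamma_0\backslash\HH$.

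\begin{lem}\label{lem:crit}
For large $D$, one has $\sum_{G\in\Gamma_0}\ee^{-d'\operatorname{dist}(\ii,G\ii)}<\infty$.
\end{lem}
\begin{proof}
We measure derivatives in the spherical metric. Then $|G'(\ii)|=1/\cosh\operatorname{dist}(\ii,G\ii)$, and
\[|G_j'(w)|\lesssim D^{-1}(1+|w^{-1}-a_j|^{-2}),\qquad|(G_j^{-1})'(w)|\lesssim D^{-1}(1+|w-a_j|^{-2}).\]
Let $w\in\Delta_k^+$. The sum of $|G'(w)|^{d'}$ over the generators and their inverses $G\ne G_k^{-1}$ is at most a constant times
\[mD^{-d'}+\sum_{j\ne k}\Big(\frac{Q^2}{D|j-k|^2}\Big)^{d'}\lesssim m(D\rho^2)^{-d'}\le D^{d-d'(1-2\theta)},\]
where we used $2d'<1$. This tends to $0$, and the same bound holds on $\Delta_k^-$. The chain rule along reduced words concludes the proof.
\end{proof}

\subsection{The affine model}
Define $\Psi\big(n^+(x)n^-(p)a(s)\big):=n^-(p)n^+(x)a(s+2xp)$. On labels,
\[\Psi(x,p,s)=\Big(\frac x{1+xp},\ p(1+xp),\ s+2xp-2\log(1+xp)\Big).\]
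This is a contact map, and $\Psi=\operatorname{Id}+\mathcal O(|\zeta|^3)$. The geodesic $\Psi(x,p)$ ends at $1/p$.

The left actions of $n^+(b)$ and $a(t)$ send $(x,p,s)$ to $(x+b,p,s)$ and to $(\ee^tx,\ee^{-t}p,s+t)$. Thus $\Psi$ commutes with $a(t)$. By its definition, $\Psi^{-1}n^-(b)\Psi$ sends $(x,p,s)$ to $(x,p+b,s-2bx)$. Therefore
\[\widehat G_j:=n^+(a_j)\,a(-T)\,\Psi^{-1}n^-(-a_j)\Psi\]
is affine:
\begin{equation}\label{eq:affine}
\widehat G_j(x,p,s)=\big(a_j+x/D,\ D(p-a_j),\ s+2a_jx-T\big).
\end{equation}
Let $\widehat G_j^\tau$ be the same map with the last component decreased by $\tau$.

Consider the Cantor set
\[\mathcal C=\Big\{\sum_{l\ge0}a_{w_l}D^{-l}~:~w_l\in\{1,\dots,m\}\Big\}\subset[0,2\rho].\]
The map $\widehat G_j$ sends $\mathcal C\times(a_j+\mathcal C/D)$ onto $(a_j+\mathcal C/D)\times\mathcal C$. Together, these maps act on $\mathcal C\times\mathcal C$ as the full shift on $m$ symbols.

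\begin{lem}\label{lem:sparse}
For large $D$, the set $Z=D^{-3/4}\mathcal C\times D^{-1/4}\mathcal C$ is sparse.
\end{lem}
\begin{proof}
Let $Z^k$ contain one point for each choice of the first $k$ digits of both coordinates. Every point of $Z$ is within $2\rho\varrho_k$ of $Z^k$.

If two elements of $\mathcal C$ first differ at the digit $l$, their distance lies in $D^{-l}[\frac1{2Q},2\rho]$. Let $(\Delta x,\Delta p)$ be the difference of two points of $Z$. Unless it vanishes, $|\Delta x|$ lies in some interval $D^{-l-3/4}[\frac1{2Q},2\rho]$, and $|\Delta p|$ in some interval $D^{-l'-1/4}[\frac1{2Q},2\rho]$. Since $\rho Q=D^d\ll D^{1/2}$, one of $|\Delta x|,|\Delta p|$ is at least ten times the other.

The map $\zeta\mapsto(A,B)$ is $C^1$-close to the identity. So for $t\in[1,2]$, the two lines are at distance at least $\frac12\max(|\Delta x|,|\Delta p|)$. For distinct points of $Z^k$, this is at least $\varrho_kD^{1/2}/4Q>100\varrho_k$.
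\end{proof}

\subsection{Realization of the model}
Let $H_j=n^+(a_j)a(-T/4)$, and define the \emph{boxes}
\[\mathcal V_0=\{\tfrac14\le t\le2,\ |\xi|\le\sqrt\rho\},\qquad\mathcal V_j=H_j\{\tfrac14\le t\le2,\ |\xi|\le D^{-1/4}\}.\]
On $\mathcal V_j$ we have $\Im w\asymp D^{-1/4}$ and $|\Re w-a_j|\le D^{-1/2}$. Hence the boxes are disjoint and contained in $\mathcal U$. We view them as subsets of $Y$.

\begin{prop}\label{prop:horse}
For large $D$, there are smooth functions $f^\tau$ on $Y$, for $|\tau|\le D^{-500}$, which are supported in the boxes and depend continuously on $\tau$ in $C^\infty$. Their $C^2$ norms tend to $0$ as $D\to\infty$. The geodesic flow of $(1+f^\tau)^2\hyp$ has a compact invariant set $\Omega_\tau$ with the following properties.
\begin{enumerate}
\item[(a)] The orbits of $\Omega_\tau$ are coded by the sequences $w\in\{1,\dots,m\}^{\mathbb Z}$, up to shift. The orbit with code $w$ leaves $\mathcal U$ transversally through the sides $\partial\Delta^-_{w_j}$, in this order.
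\item[(b)] The closed orbit coded by $w\in\{1,\dots,m\}^{\mathbb Z/n\mathbb Z}$ has $\Lambda=nT$, and its length is $n(T+\tau)-\ell_1(w)$, where
\begin{equation}\label{eq:length}
\ell_1(w)=\frac{2D}{Q^2}\sum_{j\in\mathbb Z/n\mathbb Z}\ \sum_{l\ge1}w_jw_{j-l}D^{-l}\in[0,4n\rho^2].
\end{equation}
\item[(c)] Outside the boxes, the orbits of $\Omega_\tau$ project to hyperbolic segments which do not depend on $\tau$. They lie on a family of geodesics of Hausdorff dimension less than $1$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{1.} Let $N=N(\theta)$ be large. Proposition \ref{prop:jet} gives functions $f_\pm$, independent of $D$, whose scattering maps satisfy $\Psi_\pm=\Psi^{\pm1}+\mathcal O(|\zeta|^N)$.

We place $f_+$ in $\mathcal V_0$. We place $f_-$ in each $\mathcal V_j$, $j\ge1$, by means of $H_j$. In both cases we multiply by a cutoff in $\xi$ which equals $1$ on the middle half of the box. Since $f_\pm=\mathcal O(\xi^4)$, the resulting $C^2$ norms are $\mathcal O(\rho)$ and $\mathcal O(D^{-1/2})$.

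\textbf{2.} Consider the contact map
\[F_j^\tau:=\Psi_-\,H_j^{-1}G_j\,\Psi_+\,(\widehat G_j^\tau)^{-1}H_j\]
on the complex $D^{-2}$-neighborhood of $Z$. Since $\Psi$ commutes with $a(t)$,
\[\Psi^{-1}H_j^{-1}G_j\Psi=\Psi^{-1}a(-3T/4)\,n^-(-a_j)\Psi=H_j^{-1}\widehat G_j.\]
So $F_j^0$ would be the identity if $\Psi_\pm$ were equal to $\Psi^{\pm1}$.

The map $(\widehat G_j^\tau)^{-1}H_j$ sends $(x,p)$ to $(D^{3/4}x,\ a_j+D^{-3/4}p)$. Hence $\Psi_+$ is applied at points of norm $\mathcal O(\rho)$. The map $H_j^{-1}G_j$ has derivative $\mathcal O(D)$ there, and $\Psi_-$ is then applied at points of norm $\mathcal O(\rho D^{-1/4})$. Therefore
\[|F_j^\tau|\le C_N(D\rho^N+D^{-N/4})+|\tau|\le D^{-400},\]
provided $N$, and then $D$, are large enough.

By Lemma \ref{lem:sparse} and Proposition \ref{prop:newton}, there is a function whose scattering map $\mathcal S_j^\tau$ satisfies $\mathcal S_j^\tau F_j^\tau=\operatorname{Id}$ on $Z\times\R$. We place it in $\mathcal V_j$ by means of $H_j$, where it comes after $f_-$. Let $f^\tau$ be the sum of all the functions we have placed.

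\textbf{3.} Consider a geodesic which is about to enter $\mathcal V_0$, with label in $\mathcal C\times(a_j+\mathcal C/D)\times\R$. It crosses the central part of $\mathcal V_0$, and its label is transformed by $\Psi_+$. The reciprocal of its endpoint is now $p+\mathcal O(\rho^N)=a_j+\mathcal O(\rho/D)$. As $|w|$ keeps increasing, the geodesic meets no other box, and it leaves $\mathcal U$ through $\partial\Delta_j^-$.

After applying $G_j$, it enters $\mathcal U$ through $\partial\Delta_j^+$ and crosses the central part of $\mathcal V_j$. At heights $\mathcal O(D^{-1/4})$ in $\{|w|\le2\}$, its real part is $a_j+\mathcal O(\rho D^{-1/2})$. So it avoids the other boxes $\mathcal V_i$, $i\ge1$, and comes back to $\mathcal V_0$. In total, the label has been transformed by
\[H_j\,\mathcal S_j^\tau\,\Psi_-\,H_j^{-1}G_j\,\Psi_+=H_j\,\mathcal S_j^\tau F_j^\tau\,H_j^{-1}\widehat G_j^\tau.\]
On the labels under consideration this map equals $\widehat G_j^\tau$, because $H_j(Z)=(a_j+\mathcal C/D)\times\mathcal C$.

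\textbf{4.} Let $\Omega_\tau$ be the union of these orbits. Property (a) follows from Step 3. For a periodic code $w$, the value of $x$ just before the symbol $w_j$ is used is $\sum_{l\ge1}a_{w_{j-l}}D^{1-l}$. The length of the orbit is the total decrease of $s$ in \eqref{eq:affine}, which gives \eqref{eq:length}.

The smooth return map agrees with \eqref{eq:affine} on a product of perfect sets, so the two maps have the same differential there. This gives $\Lambda=nT$. Finally, the geodesics in (c) are the images of $\mathcal C\times\mathcal C$ under finitely many smooth maps which do not depend on $\tau$, and $\dim_H(\mathcal C\times\mathcal C)\le2d<1$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We now prove Theorem \ref{thm:ex}. We may assume $\varepsilon<d$. Choose $d'\in(d,\frac12)$ with $d'\le d+\varepsilon/2$, and put $c=\frac\varepsilon4\min(1,\kappa^{-1})$. We fix a small $\eta=\eta(\varepsilon,\kappa)$, and then take successively $D$, $R$ and $L$ large.

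\subsection{Closing the surface}
Let $Y_R$ be the closed $R$-neighborhood of the convex core of $Y$. We assume that the interior of $Y_{R/2}$ contains the boxes and the projection of $\Omega_\tau$.

The double of the convex core is a closed oriented hyperbolic surface, and it is covered by $Y$. By Scott's theorem \cite{Sco78}, any compact subset of $Y$ embeds in an intermediate finite covering. We let $(M,\hyp)$ be such a covering in which $Y_{R+2L}$ embeds.

\begin{lem}\label{lem:sum}
Let $V=-d'-c$ on $Y_R$ and $V=-1-c$ on $M\setminus Y_R$. If $L$ is large enough, then $\sum\exp\int_{\gamma^0}V<\infty$, the sum running over the closed hyperbolic geodesics $\gamma^0$ of $M$.
\end{lem}
\begin{proof}
The lifts of $Y_R$ to $\HH$ are convex, and they are at distance at least $4L$ from each other. Fix a maximal $1$-separated net in $\HH$. A ball of radius $l$ contains $\mathcal O(\ee^l)$ net points. By Lemma \ref{lem:crit}, a ball centered within distance $1$ of a lift of $Y_R$ contains at most $C_R\ee^{d'l}$ net points within distance $1$ of that lift. The constant $C_R$ does not depend on $L$ or $M$.

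Let $\gamma^0$ have length in $[nL,(n+1)L)$. Lift one period of $\gamma^0$, starting in a fixed compact fundamental domain, and cut off $n$ consecutive pieces of length $L$. Each piece consists of three segments of lengths $l_1,l_2,l_3\ge0$. The middle one lies in a lift of $Y_R$, and the other two lie outside the lifts.

For each piece, we record the integer parts of the $l_i$ and net points nearest to the ends of the segments. Given the previous records and these integer parts, there are $\mathcal O_R(\ee^{l_1+d'l_2+l_3})$ choices for the new net points. The weight of the piece is $\ee^{-l_1-d'l_2-l_3-cL}$. So the sum of the weights over the possible records of one piece is $\mathcal O_R(L^3\ee^{-cL})$, which is at most $\frac12$ for large $L$.

The last net point determines the deck transformation of $\gamma^0$ up to a number of choices independent of $n$. The series is thus bounded by a constant times $\sum2^{-n}$.
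\end{proof}

Fix a smooth function $\Theta:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Define
\[u_0=-(\log\kappa)\,\Theta\big(\operatorname{dist}(\cdot,Y_0)/R\big)\ \text{ on }Y_R,\qquad u_0=-\log\kappa\ \text{ on }M\setminus Y_R.\]
The first two derivatives of $u_0$ are $\mathcal O(1/R)$.

Let $E\subset M$ be the union of the boxes and of the projection of $\Omega_\tau$. This closed set does not depend on $\tau$. Choose a smooth function $f_1\ge0$ on $M$ which vanishes exactly on $E$, and does so to infinite order. We study the metrics
\[g_{\mu,\tau}=\ee^{2u}\hyp,\qquad u=u_0+\log(1+f^\tau)+\mu f_1,\qquad|\mu|\le\mu_0,\ |\tau|\le D^{-500}.\]
For $D,R$ large and $\mu_0$ small, we have
\begin{equation}\label{eq:small}
|u-u_0|+|\nabla u|+|\nabla^2u|\le\eta.
\end{equation}
Since $u_0+\mu f_1$ vanishes to infinite order on $E$, the set $\Omega_\tau$ is invariant for the flow of $g_{\mu,\tau}$, and Proposition \ref{prop:horse} still applies to it.

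\subsection{Curvature and pressure}
\begin{prop}\label{prop:12}
Every metric $g_{\mu,\tau}$ has negative curvature and satisfies items (1) and (2) of Theorem \ref{thm:ex}.
\end{prop}
\begin{proof}
\textbf{1.} We have $-K=\ee^{-2u}(1+\Delta u)$, where $\Delta=\operatorname{div}\nabla$ is taken for $\hyp$. The function $\ee^{-u_0}$ lies between $1$ and $\kappa$, so \eqref{eq:small} gives the curvature bounds. Closed orbits of $\Omega_\tau$ have $\Lambda/\ell\le T/(T-1)$, so $\gamma_0\le1+\varepsilon$.

\textbf{2.} Let $\gamma$ be a closed geodesic of $g_{\mu,\tau}$, and let $\gamma^0$ be the hyperbolic geodesic freely homotopic to it. We have $\Lambda(\gamma)=\int_\gamma U$, where $U>0$ is the periodic solution of $U'+U^2=-K$. Dividing this equation by $U$ and integrating gives $\int U=\int(-K)/U$. By the Cauchy--Schwarz inequality, as in \cite{OS84},
\begin{equation}\label{eq:OS}
\Lambda(\gamma)\ge\int_\gamma\sqrt{-K}\,\dd s=\int_\gamma\sqrt{1+\Delta u}\,\dd s_{\rm hyp}\ge(1-C\eta)\,\ell_{\rm hyp}(\gamma^0).
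\end{equation}
We also claim that
\begin{equation}\label{eq:len}
\ell(\gamma)=(1+\mathcal O(\eta))\int_{\gamma^0}\ee^{u_0}\,\dd s_{\rm hyp}.
\end{equation}
The upper bound holds because $\gamma$ minimizes length in its homotopy class.

For the lower bound, lift both curves to the cylinder associated with $\gamma^0$. The hyperbolic geodesic curvature of $\gamma$ is at most $|\nabla u|\le\eta$. At a point of $\gamma$ whose distance $r$ to $\gamma^0$ is maximal, this curvature is at least $\tanh r$. Hence $r=\mathcal O(\eta)$. The orthogonal projection from $\gamma$ to $\gamma^0$ is onto and $1$-Lipschitz, and \eqref{eq:len} follows from \eqref{eq:small}.

\textbf{3.} Let $q\in[0,2]$ and $s=\max(d'-q,\kappa(1-q))+\varepsilon/2$. The function $-q-sy$ is at most $-d'-2c$ at $y=1$, and at most $-1-2c$ at $y=1/\kappa$. As it is affine in $y$, we get $-q-s\ee^{u_0}\le V-c$ on $M$. For small $\eta$, \eqref{eq:OS} and \eqref{eq:len} then give
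\[-q\Lambda(\gamma)-s\ell(\gamma)\le\int_{\gamma^0}V.\]
By Lemma \ref{lem:sum}, $\Pr(-q\psi^u)\le s$.
\end{proof}

\subsection{The orbits outside the horseshoe}
Let $-\Omega_\tau$ be the set $\Omega_\tau$ with reversed velocities. By Proposition \ref{prop:horse}(a), it is disjoint from $\Omega_\tau$. Each nontrivial free homotopy class contains exactly one closed geodesic $\gamma$ of $g_{\mu,\tau}$. We regard $\ell(\gamma)$ and $\Lambda(\gamma)$ as functions of the parameters.

\begin{lem}\label{lem:out}
The following bounds are uniform in $\gamma,\mu,\tau$.
\begin{enumerate}
\item[(a)] $|\partial_\mu^k\ell(\gamma)|+|\partial_\mu^k\Lambda(\gamma)|\le C_k\ell(\gamma)$ for every $k$.
\item[(b)] $\partial_\mu\ell(\gamma)\ge c_1>0$ if $\gamma$ is not an orbit of $\pm\Omega_\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{1.} Write the geodesic for nearby values of $\mu$ as a normal graph over a given one. The graph solves a second order equation whose coefficients have all their derivatives bounded independently of $\gamma$. The linearized operator is $r\mapsto r''+Kr$. By the maximum principle, its inverse is bounded from $C^0$ to $C^2$, uniformly in the period.

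Likewise, the linearized Riccati operator $w\mapsto w'+2Uw$ has an inverse which is uniformly bounded on $C^0$. Differentiating both equations in $\mu$, we find that all $\mu$-derivatives of the graph and of $U$ are bounded in supremum norm. Integrating over a period gives (a).

\textbf{2.} We show that a complete geodesic of $g_{\mu,\tau}$ contained in $E$ is an orbit of $\pm\Omega_\tau$. It cannot remain in a box, since the curvature is negative. So it contains a segment outside the boxes. This segment is hyperbolic, and it is covered by the segments of Proposition \ref{prop:horse}(c).

A different geodesic of $\HH$ meets a lift of the segment in at most one point, and this point depends smoothly on the geodesic. The family has dimension less than $1$, so such transverse intersections cover a set of measure zero. Our geodesic is therefore tangent to the projection of an orbit of $\Omega_\tau$, and the two coincide.

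\textbf{3.} By the first variation formula, $\partial_\mu\ell(\gamma)=\int_\gamma f_1\,\dd s$. If (b) fails, there are parameters $(\mu_n,\tau_n)\to(\mu,\tau)$ and closed orbits $\gamma_n\not\subset\pm\Omega_{\tau_n}$ with $\int_{\gamma_n}f_1\to0$. Since $f_1$ is Lipschitz and nonnegative, $\sup_{\gamma_n}f_1\to0$. By Step 2, every limit point of the orbits $\gamma_n$ lies in $\pm\Omega_\tau$.

After reversing $\gamma_n$ if necessary, we may assume that it lies in a small neighborhood of $\Omega_\tau$. It then leaves $\mathcal U$ only through the sides $\partial\Delta_j^-$. So it is freely homotopic to a closed orbit of $\Omega_{\tau_n}$, and hence equal to it. This is a contradiction.
\end{proof}

\subsection{Averaging the trace}
Fix $\chi\in C_c^\infty(T-2,T+2)$ with $\chi=1$ on $[T-1,T+1]$. Fix an integer $n_0\ge12T$. For $k\ge1$, put
\[\lambda_k=\pi Q^2D^{k-1},\qquad n=n_0k,\]
so that $n\asymp\log\lambda_k$. For $q\in\{0,1\}$, define
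\[\Sigma_k^q(\mu,\tau):=\sum_\gamma\frac{\ell^\sharp(\gamma)}{\ell(\gamma)}\,\frac{\ee^{\ii\lambda_k\ell(\gamma)}}{|\det(I-P_\gamma)|^q}\,\chi\Big(\frac{\ell(\gamma)}n\Big).\]
This is a continuous function of $(\mu,\tau)$. Recall that $|\det(I-P_\gamma)|=\ee^{\Lambda}+\ee^{-\Lambda}-2$.

\begin{prop}\label{prop:lower}
Let $O$ be a nonempty open set of parameters. For all large $k$,
\[\sup_O|\Sigma_k^q|\ge\frac1n\Big(\frac m{2D^q}\Big)^n.\]
\end{prop}
\begin{proof}
Choose smooth probability densities $\varpi_1,\varpi_2$ whose product is supported in $O$. Consider the average
\[\mathcal A=\iint\Sigma_k^q(\mu,\tau)\,\ee^{-\ii\lambda_kn(T+\tau)}\varpi_1(\mu)\varpi_2(\tau)\,\dd\mu\dd\tau.\]
Only $\ee^{\mathcal O(n)}=\lambda_k^{\mathcal O(1)}$ homotopy classes contribute, and they all have length $\mathcal O(n)$.

\textbf{1.} Let $\gamma$ be outside $\pm\Omega_\tau$. We integrate by parts in $\mu$. By Lemma \ref{lem:out}, the phase is not stationary, and the derivatives of the phase $\ell(\gamma)$ and of the amplitude are bounded by powers of $n$. So $\gamma$ contributes $\mathcal O(\lambda_k^{-\infty})$, uniformly in $\gamma$.

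\textbf{2.} Let $\gamma\subset\pm\Omega_\tau$ have a code of length $n'\ne n$. By Proposition \ref{prop:horse}(b), the phase is $\lambda_k(n'-n)\tau$ up to a constant. Integrating by parts in $\tau$ gives $\mathcal O(\lambda_k^{-\infty})$ again.

\textbf{3.} For codes of length $n$, the cutoff $\chi$ equals $1$. The ratio $\ell^\sharp/\ell$ is the number of distinct rotations of the code, divided by $n$. The sets $\Omega_\tau$ and $-\Omega_\tau$ give the same contribution. Hence
\[\mathcal A=\frac2n\,(D^n+D^{-n}-2)^{-q}\sum_{w\in\{1,\dots,m\}^{\mathbb Z/n\mathbb Z}}\ee^{-\ii\lambda_k\ell_1(w)}+\mathcal O(\lambda_k^{-\infty}).\]
By \eqref{eq:length}, $\lambda_k\ell_1(w)=2\pi\sum_j\sum_{l\ge1}w_jw_{j-l}D^{k-l}$. The terms with $l\le k$ are multiples of $2\pi$. Among the remaining terms, those which involve a given variable $w_j$ have total size at most $4\pi m^2/(D-1)$. This is at most $\frac1{20}$ for large $D$, because $d<\frac12$.

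By Lemma \ref{lem:dob}, the sum over $w$ has modulus at least $(m/2)^n$. The main term is thus at least $\frac2n(m/2D^q)^n$. This is bounded below by a fixed negative power of $\lambda_k$, so it dominates the error.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:ex}}
We use the local trace formula of Jin--Zworski \cite[Theorem 1]{JZ17}, in the form given in \cite[Theorem 1]{JT22}. In dimension three it reads as follows. For each $A>0$ there is a tempered distribution $F_A$, supported in $[0,\infty)$, such that on $(0,\infty)$
\[\sum_\gamma\frac{\ell^\sharp(\gamma)\,\delta(t-\ell(\gamma))}{|\det(I-P_\gamma)|}=\sum_{z\text{ resonance},\ \Re z>-A}\ee^{zt}+F_A(t).\]
Moreover, for each $\varepsilon'>0$, the Fourier transform of $F_A$ extends holomorphically to $\Im\lambda<A-\varepsilon'$ and is $\mathcal O((1+|\lambda|)^8)$ there.

Put $\sigma_q=d-q-\varepsilon$ and $\phi_k(t)=t^{-1}\ee^{\ii\lambda_kt}\chi(t/n)$. By integration by parts, the integral of $\phi_k$ against a fixed exponential polynomial is $\mathcal O(\lambda_k^{-\infty})$.

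\textbf{1.} Suppose that $g_{\mu,\tau}$ violates item (3). Take $A$ with $\ess<-A<\sigma_1$. The sum over resonances is then finite, and
\[|\langle F_A,\phi_k\rangle|\lesssim\|\ee^{\sigma_1t}\phi_k\|_{W^{10,1}}.\]
So there is $C=C(\mu,\tau)$ such that, with $q=1$,
\begin{equation}\label{eq:upper}
|\Sigma_k^q(\mu,\tau)|\le C\lambda_k^{10}\,\ee^{n(\sigma_qT+2)}\qquad\text{for all }k\ge1.
\end{equation}
Suppose instead that $g_{\mu,\tau}$ violates item (4). We have $\Sigma_k^0=\int\phi_k\,\dd\Pi$. One integration by parts in the remainder gives \eqref{eq:upper} with $q=0$.

\textbf{2.} For fixed $q\in\{0,1\}$ and $C\in\mathbb N$, the set of parameters which satisfy \eqref{eq:upper} is closed. We claim that it has empty interior. If $D$ is large, then
\[\log\frac m{2D^q}\ge(d-q)T-2\ge\sigma_qT+3.\]
The lower bound of Proposition \ref{prop:lower} thus exceeds the right-hand side of \eqref{eq:upper} by a factor of at least $\ee^n/(Cn\lambda_k^{10})$. This factor tends to infinity, since $\ee^n\ge D^{12k}$ and $\lambda_k\le\pi D^k$. The claim follows.

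By Baire's theorem, the metric $g_{\mu,\tau}$ satisfies (3) and (4) for a residual set of parameters. It satisfies (1) and (2) by Proposition \ref{prop:12}.\qed

\begin{proof}[Proof of Corollary \ref{cor:ex}]
We apply Theorem \ref{thm:ex} with an error $\varepsilon'$, chosen last and very small. If $\kappa\ge1$, item (1) and the comparison bound $\gamma_0\ge\min\sqrt{-K}$ give $|\gamma_0-1|\le\varepsilon'$. Item (2) gives $\delta_0\le\frac12\max(d-2,-\kappa)+\varepsilon'$.

For (a), take $\kappa>1$ close to $1$, and then $d$ so close to $\frac12$ that $d-1>-\kappa/2$. Rescale the metric so that $\max K=-1$.

For (b), take $\kappa=\frac32$ and $d$ close to $\frac12$.

For (c), take $d$ close to $1-b$, take $\kappa$ large, and put $q=1+1/\kappa$. Item (2) gives $\beta_0\le(d-1+\varepsilon')/(1+2/\kappa)$. Item (3) and Theorem \ref{thm:gap} give $d-1-\varepsilon'\le\ess\le\beta_0$.

For (d), take $\kappa=\frac12$ and $d$ close to $\frac12$. Item (2) with $q=0$ gives $h_{\rm top}\le\frac12+\varepsilon'$, and item (4) concludes.
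\end{proof}

\subsection{About the scope of the results}
The metrics $g_{\mu,\tau}$ live on surfaces of large genus and are very special, since they contain an exactly affine horseshoe. They do not contradict the generic version of the pressure conjecture formulated in \cite{FW17}. They show that a proof of that version must use genericity, and cannot rest on curvature bounds alone.

We do not claim that $\ess=\beta_0$ for any given metric of variable curvature. Nor do we decide whether $\beta_0$ can be replaced by $\delta_0$ in Corollary \ref{cor:cov}: the resonances of Theorem \ref{thm:ex} belong to the base surface, and are not new resonances of its coverings.

\appendix

\section{A variational formula for $\beta_0$}\label{app:beta}
For an invariant probability measure $\mu$, let $h_\mu$ be its entropy and $\chi_\mu=\int\psi^u\dd\mu$. Then $\gamma_0=\min\chi_\mu$, and $0\le h_\mu\le\chi_\mu$ by Ruelle's inequality.

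\begin{prop}
One has $\beta_0=\max_\mu\min(h_\mu-\chi_\mu,\,-\chi_\mu/2)$. The inequalities \eqref{eq:order} hold. Moreover, $\beta_0=-\gamma_0/2$ if and only if some $\mu$ has $\chi_\mu=\gamma_0$ and $h_\mu\ge\gamma_0/2$.
\end{prop}
\begin{proof}
With $\vartheta=1/(2q-1)$, the variational principle gives
\[\beta_0=\inf_{\vartheta\in[0,1]}\max_\mu\Big(\vartheta h_\mu-\frac{1+\vartheta}2\chi_\mu\Big).\]
The function in parentheses is affine in each variable and upper semicontinuous in $\mu$. By the minimax theorem we may exchange the two extrema. The infimum over $\vartheta$ is attained at $0$ or at $1$, which gives the formula and the last claim.

Finally, $\delta_0=\max_\mu(\frac12h_\mu-\chi_\mu)$, and
\[-\chi_\mu\le\tfrac12h_\mu-\chi_\mu\le\min(h_\mu-\chi_\mu,-\chi_\mu/2)\le-\gamma_0/2.\]
Taking maxima over $\mu$ gives \eqref{eq:order}.
\end{proof}

\section{A lower bound for exponential sums with weak interactions}
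The next lemma is a standard fact of high temperature statistical mechanics; see \cite{Bar16} for this type of induction.

\begin{lem}\label{lem:dob}
Let $w_1,\dots,w_n$ be independent random variables. Let
\[H=\sum_ih_i(w_i)+\sum_{\{i,j\}}h_{ij}(w_i,w_j)\]
be complex valued, where the second sum runs over unordered pairs of distinct indices. Assume that $\|h_i\|_\infty+\sum_{j\ne i}\|h_{ij}\|_\infty\le\frac1{20}$ for every $i$. Then $|\mathbb E\,\ee^H|\ge2^{-n}$.
\end{lem}
\begin{proof}
We argue by induction on $n$. We prove at the same time that
\[|\mathbb E(\phi(w_i)\ee^H)|\le2\|\phi\|_\infty|\mathbb E\,\ee^H|\]
for every index $i$ and every bounded function $\phi$. There is nothing to prove for $n=0$.

Fix $i$. Let $H_0$ be the sum of the terms which do not involve $w_i$, and let $\mathbb E'$ be the expectation over the other variables. For fixed $w_i$ and $t\in[0,1]$, the function $H_t=H_0+t\sum_jh_{ij}(w_i,\cdot)$ satisfies the hypothesis in $n-1$ variables. By induction, $\mathbb E'\ee^{H_t}\ne0$ and
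\[|\partial_t\log\mathbb E'\ee^{H_t}|\le2\sum_j\|h_{ij}\|_\infty.\]
Hence $\mathbb E'\ee^H=\ee^{\psi(w_i)}\,\mathbb E'\ee^{H_0}$ with $|\psi|\le\frac1{10}$. Since $|\mathbb E\,\ee^\psi|\ge0.89$ and $|\ee^\psi|\le1.11$, both claims follow.
\end{proof}

\end{document}
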